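# Isospectrality on all differential forms beyond almost inner automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct closed simply connected Riemannian manifolds whose Hodge Laplacians have the same spectrum on $p$-forms for every $p$, but which are nowhere locally isometric. Such pairs exist in every dimension at least five, starting with $S^2\times S^3$. In dimension nine they can be taken to be Einstein. We also disprove Gornet's conjecture that deformations of nilmanifolds which preserve the spectra on functions and 1-forms come from almost inner automorphisms. Finally, we give a real Lie algebra whose almost inner derivations modulo inner ones form a simple Lie algebra.

## 1. Introduction

Call two closed Riemannian manifolds *Hodge isospectral* if, for every $p$, their Laplacians $dd^*+d^*d$ on $p$-forms have the same eigenvalues with multiplicities. This is the meaning of "isospectral" in the paper of Gordon and Wilson [GW], who introduced almost inner automorphisms and derivations to construct continuous families of such manifolds.

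Their construction is as follows. Let $\Gamma$ be a lattice in a simply connected nilpotent Lie group $G$. An automorphism $\Psi$ of $G$ is *$\Gamma$-almost inner* if $\Psi(\gamma)$ is conjugate to $\gamma$ in $G$ for every $\gamma\in\Gamma$. For every left-invariant metric $g$, the metrics $g$ and $\Psi^*g$ on $\Gamma\backslash G$ are then Hodge isospectral.

Burde, Dekimpe and Verbeke [BDV] began the systematic algebraic study of almost inner derivations. We address the geometric question behind that theory: how much of Hodge isospectrality do this mechanism and its generalizations explain?

### Previous results

**Local geometry.** The Hodge isospectral manifolds of Milnor [Mi], Gordon–Wilson, Sunada [Su] and DeTurck–Gordon [DG] have a common Riemannian cover. Lauret, Miatello and Rossetti [LMR] found Hodge isospectral lens spaces that Sunada's method does not explain; see also [Co]. These too are locally isometric.

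For the Laplacian on functions alone, locally non-isometric examples were found by Gordon [Go] and Szabó [Sz], and simply connected ones by Schueth [S1]; see [S2] for more. Schueth showed that the examples of [S1] are in general distinguished by the spectrum on 1-forms. To my knowledge, all previously known Hodge isospectral closed manifolds are locally isometric, and no non-isometric simply connected pair was known.

**Nilmanifolds.** Ouyang and Pesce [OP] proved that isospectral deformations of two-step nilmanifolds come from $\Gamma$-almost inner automorphisms. Gornet [Gt] found three-step deformations that do not, but they change the spectrum on 1-forms. She conjectured [Gt, §1]:

> Continuous families of nilmanifolds that are isospectral on functions and on 1-forms must arise from the Gordon–Wilson method.

### New results

Two manifolds are *nowhere locally isometric* if no nonempty open subset of one is isometric to an open subset of the other.

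**Theorem A.** *For every $d\ge5$, some closed simply connected $d$-manifold carries two metrics of positive Ricci curvature that are Hodge isospectral and nowhere locally isometric. One can take $S^2\times S^3$ for $d=5$, $S^3\times S^3$ for $d=6$, and $S^2\times S^3\times S^{d-5}$ for $d\ge7$.*

*For every $m\ge2$, some closed simply connected $(2m+1)$-manifold carries $2^{m-1}$ metrics that are pairwise Hodge isospectral and nowhere locally isometric.*

**Theorem B.** *There are two closed simply connected Sasaki–Einstein 9-manifolds that are Hodge isospectral and nowhere locally isometric.*

**Theorem C.** *There is a simply connected four-step nilpotent Lie group $G$ of dimension 13 that admits lattices, together with a smooth family of left-invariant metrics $q_s$, $s\in\mathbb R/2\pi\mathbb Z$, such that for every lattice $\Gamma$:*

1. *the manifolds $(\Gamma\backslash G,q_s)$ are all Hodge isospectral;*
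2. *for each $s_0$, there are only finitely many $s$ for which $(\Gamma\backslash G,q_s)$ is isometric to $(\Gamma\backslash G,\Psi^*q_{s_0})$ for some $\Gamma$-almost inner $\Psi$.*

*In particular, Gornet's conjecture is false.*

Theorem C uses rotations whose orbits lie inside the orbits of a smaller group. The same idea gives, in Section 7, a real Lie algebra with $\mathrm{AID}/\mathrm{Inn}\cong\mathfrak{su}(2)$. This answers two questions of Kunyavskii and Ostapenko [KO].

The families in Theorems A and B are finite, and the metrics in Theorem C are locally isometric. I do not know whether the local geometry can change along a continuous Hodge isospectral family.

### Method

Theorems A and B come from a general principle, Theorem 3.1. Over a Kähler manifold, with a circle bundle whose curvature is a multiple of the Kähler form, reversing the circle action on the fibre of an associated bundle does not change the Hodge spectrum.

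Fourier decomposition along circle fibres is familiar from [Go, S2, GKSW], and the examples in [Go, Sz] also reverse the sign of part of a curvature form. The new ingredient is an intertwining operator that comes from the Kähler identities. It need not be induced by any isometry, and it works on forms of all degrees.

Manifolds are connected, and forms are complex-valued.

## 2. A hidden reflection

Let $(B,h,\omega)$ be a closed Kähler manifold of complex dimension $n$. Let $S\to B$ be a principal $\mathbb R/2\pi\mathbb Z$-bundle with generator $\xi$ and a real connection form $\eta$ satisfying
$$\eta(\xi)=1,\qquad d\eta=c\,\omega\qquad(c\in\mathbb R).\tag{1}$$
We omit pullbacks from the notation. For $k\in\mathbb Z$ put
$$\mathcal A_k=\{\alpha\in\Omega(S):\ \iota_\xi\alpha=0,\ \mathcal L_\xi\alpha=ik\alpha\},\qquad D=d-\eta\wedge\mathcal L_\xi,\qquad L=\omega\wedge{}.$$
Give $\mathcal A_k$ the $L^2$ inner product of $h+\eta^2$. Complex conjugation maps $\mathcal A_k$ onto $\mathcal A_{-k}$. It commutes with $D$, $L$ and their formal adjoints.

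**Proposition 2.1.** *The completion of $\mathcal A_k$ is an orthogonal Hilbert sum of finite-dimensional graded subspaces $W\subset\mathcal A_k$, each invariant under $D,L,D^*,L^*$. For each $W$ there is a degree-preserving complex-linear unitary map $U:W\to\overline W$ with*
$$UD=DU,\qquad UL=-LU.\tag{2}$$

An antiholomorphic isometry of $B$ lifting to $S$ would give an operator satisfying (2). The proposition gives one without any symmetry assumption.

*Proof.* The space $\mathcal A_k$ consists of the forms on $B$ with values in a Hermitian line bundle. The operator $D$ is a unitary connection with $D^2=-ikcL$. This curvature has type $(1,1)$, so $D=\partial+\bar\partial$ is the Chern connection of a holomorphic structure.

Let $N$ be the degree operator and put $E=iL$. Below, $[\ ,\ ]$ denotes the graded commutator. The formula for $D^2$, the equation $d\omega=0$ and the Kähler identities for Hermitian holomorphic bundles [De, VI.5 and VII.1] give
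$$\partial^2=\bar\partial^2=0,\qquad[\partial,\bar\partial]=-kcE,\qquad[E,\partial]=[E,\bar\partial]=0,$$
$$[E,E^*]=N-n,\qquad[E^*,\partial]=\bar\partial^*,\qquad[E^*,\bar\partial]=-\partial^*.$$
Replacing $L$ by $E$ has removed every factor of $i$. Put $\Box=[\bar\partial,\bar\partial^*]$. The graded Jacobi identity gives
$$[\partial,\bar\partial^*]=0,\qquad[\partial,\partial^*]=\Box-kc(N-n),$$
$$[\Box,\bar\partial]=0,\qquad[\Box,\partial]=kc\,\partial,\qquad[\Box,E]=kcE.$$
These relations and their adjoints show that the **real** vector space
$$\mathfrak l=\operatorname{span}_{\mathbb R}\{1,N,\Box,\partial,\bar\partial,E,\partial^*,\bar\partial^*,E^*\}$$
is closed under graded commutators and adjoints.

Call a nonzero finite-dimensional $\mathfrak l$-invariant complex subspace $W\subset\mathcal A_k$ a *block* if it has an antiunitary map $T:W\to W$ commuting with $\mathfrak l$. Choose a maximal family of mutually orthogonal blocks, and let $\mathcal H$ be its orthogonal complement in the completion of $\mathcal A_k$. We claim that $\mathcal H=0$.

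The operator $\Box$ is elliptic and self-adjoint, and it commutes with $N$. So the completion of $\mathcal A_k$ is the Hilbert sum of the joint eigenspaces of $N$ and $\Box$, which are finite-dimensional and consist of smooth forms. Each block is spanned by joint eigenforms. Hence $\mathcal H$ is the Hilbert sum of its intersections with these eigenspaces.

Suppose $\mathcal H\ne0$, and choose a joint eigenform $v\in\mathcal H$ of least possible degree. The smooth forms in $\mathcal H$ are preserved by $\mathfrak l$, because $\mathfrak l$ is closed under adjoints. Minimality of the degree therefore gives
$$\partial^*v=\bar\partial^*v=E^*v=0.$$

Let $W_{\mathbb R}$ be the real span of all forms $R_1\cdots R_jv$ with $j\ge0$ and $R_i\in\{\partial,\bar\partial,E\}$. It is finite-dimensional, since these operators raise degree.

We have $\mathfrak lv\subset W_{\mathbb R}$, because the eigenvalues of $N$ and $\Box$ are real. For homogeneous $Q\in\mathfrak l$, the identity
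$$QR_1w=[Q,R_1]w\pm R_1Qw$$
then shows by induction on $j$ that $\mathfrak l$ preserves $W_{\mathbb R}$.

The inner product is real on $W_{\mathbb R}$. Indeed, for $w\in W_{\mathbb R}$,
$$\langle R_1\cdots R_jv,w\rangle=\langle v,R_j^*\cdots R_1^*w\rangle,$$
and the component of any element of $W_{\mathbb R}$ in degree $\deg v$ is a real multiple of $v$.

It follows that the sum $W_{\mathbb R}+iW_{\mathbb R}$ is direct, and that $T(w+iw')=w-iw'$ is antiunitary and commutes with $\mathfrak l$. This is a block inside $\mathcal H$, contradicting maximality. So $\mathcal H=0$.

On a block, $T$ commutes with $N$, $D$ and $iL$. Being antilinear, it anticommutes with $L$. Thus $U\alpha=\overline{T\alpha}$ has the required properties. ∎

## 3. The reversal theorem

Keep the data (1). Let $(Y,g_Y)$ be any closed Riemannian manifold with an isometric circle action, generated by a vector field $V$. Define
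$$M^\pm=(S\times Y)/S^1,$$
where the free circle action is generated by $\xi\mp V$. The quotient map identifies $\ker\eta\oplus TY$ with the tangent space of $M^\pm$. Give $M^\pm$ the metric that corresponds to the orthogonal sum $h\oplus g_Y$.

**Theorem 3.1.** *The manifolds $M^+$ and $M^-$ are Hodge isospectral.*

*Proof.* Pull a form on $M^\pm$ back to $S\times Y$ and discard its terms containing $\eta$. This identifies $\Omega(M^\pm)$ with the forms $\gamma$ on $S\times Y$ such that
$$\iota_\xi\gamma=0,\qquad\mathcal L_\xi\gamma=\pm\mathcal L_V\gamma.$$
The pullback itself is $\gamma\pm\eta\wedge\iota_V\gamma$. Up to the constant factor $2\pi$, the identification preserves $L^2$ inner products.

Put $\Omega_k(Y)=\{\beta:\mathcal L_V\beta=ik\beta\}$. By Fourier decomposition, the orthogonal sum
$$\bigoplus_{k\in\mathbb Z}\mathcal A_{\pm k}\otimes\Omega_k(Y)$$
is dense in $\Omega(M^\pm)$. Differentiate $\gamma\pm\eta\wedge\iota_V\gamma$ and discard the terms containing $\eta$. This shows that the exterior derivative of $M^\pm$ is
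$$d^\pm(\alpha\otimes\beta)=D\alpha\otimes\beta+(-1)^{\deg\alpha}\bigl(\alpha\otimes d\beta\ \pm\ c\,L\alpha\otimes\iota_V\beta\bigr).\tag{3}$$

Let $W\subset\mathcal A_k$ be a summand from Proposition 2.1. By (3), the space $W\otimes\Omega_k(Y)$ is invariant under $d^+$ and its formal adjoint. The same holds for $\overline W\otimes\Omega_k(Y)$ and $d^-$. By (2) and (3), the degree-preserving unitary bijection
$$U\otimes1:\ W\otimes\Omega_k(Y)\longrightarrow\overline W\otimes\Omega_k(Y)$$
intertwines $d^+$ with $d^-$. It therefore intertwines their adjoints, and hence the Laplacians.

As $k$ and $W$ vary, these spaces are mutually orthogonal and have dense sum in $\Omega(M^+)$ and $\Omega(M^-)$ respectively. The orthogonal projections onto them are given by integrating over $S$ against finitely many smooth forms, so they preserve smoothness. They commute with the Laplacian, since their images are invariant and the Laplacian is symmetric.

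Thus each eigenspace on $p$-forms is the direct sum of its intersections with these spaces. The maps $U\otimes1$ match those intersections, so all multiplicities agree. ∎

## 4. Proof of Theorem A

We use two standard facts [KN, Chapters IV and VI].

* An isometry between connected open subsets of complete simply connected real-analytic Riemannian manifolds extends to a global isometry.
* An isometry of a product of closed, simply connected, de Rham irreducible manifolds is a product of isometries between the factors, up to a permutation of the factors.

### Spheres without reflections

Let $h_0$ be the round metric on the unit sphere in $\mathbb R^3$, and set
$$h_\delta=(1+\delta u)h_0,\qquad u=x^2-y^2+xyz.$$
We take $\delta>0$ small enough that $h_\delta$ is a metric of positive curvature. It is real-analytic and has area $4\pi$.

**Lemma 4.1.** *If $\varphi:(S^2,h_\delta)\to(S^2,h_{\delta'})$ is an isometry, then $\delta=\delta'$ and $\varphi$ preserves orientation.*

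*Proof.* The map $\varphi$ is conformal for $h_0$. So it extends to a Möbius transformation of the unit ball, possibly reversing orientation.

Every probability measure without atoms on $S^2$ has a conformal barycentre in the open ball. This point is equivariant under Möbius transformations, and it equals $0$ exactly when the Euclidean centre of mass is $0$ [DE, §§2 and 11]. Since $u$ is a sum of spherical harmonics of degrees 2 and 3, both normalized area measures have centre of mass $0$. Hence $\varphi$ fixes $0$, so $\varphi\in O(3)$.

Now $\delta'\,u\circ\varphi=\delta u$. Comparing the components of degree 2 gives $\delta=\delta'$ and shows that $\varphi$ is diagonal with entries $\pm1$. Comparing the components of degree 3 gives $\det\varphi=1$. ∎

### Recovering the curvature of a torus bundle

Let $(X,h)$ be closed, simply connected and real-analytic, with positive Ricci curvature. Let $P\to X$ be a principal $r$-torus bundle with a connection. Let $\theta_1,\dots,\theta_r$ be the components of the connection in some basis of the Lie algebra. Assume that the forms $F_a=d\theta_a$ are parallel on $X$ and linearly independent. Put
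$$g_\varepsilon=h+\varepsilon^2\sum_a\theta_a^2,\qquad\Theta=\sum_aF_a\otimes F_a.$$

**Lemma 4.2.** *Let $P$ and $P'$ be two such bundles of rank $r$. For small $\varepsilon>0$, both metrics have positive Ricci curvature. Moreover, they are nowhere locally isometric unless $\varphi^*\Theta'=\Theta$ for some isometry $\varphi$ of $X$.*

*Proof.* Let $Z_a$ be the orthonormal vertical frame dual to $\varepsilon\theta_a$. The fibres are flat and totally geodesic, and the $F_a$ are parallel. For horizontal $v$, O'Neill's formulas [Be, 9.36] therefore give
$$\operatorname{Ric}(Z_a,Z_b)=\tfrac{\varepsilon^2}2\langle F_a,F_b\rangle,\qquad\operatorname{Ric}(v,Z_a)=0,$$
$$\operatorname{Ric}(v,v)=\operatorname{Ric}_h(v,v)-\tfrac{\varepsilon^2}2\sum_a|\iota_vF_a|^2.$$
For small $\varepsilon$ the Ricci tensor is positive. Its $r$ smallest eigenvalues are uniformly separated from the rest, and their eigenspaces span the vertical space.

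A local isometry from $P$ to $P'$ thus preserves the vertical and horizontal distributions. On a small open set it covers a local isometry $\varphi$ of $X$. It also preserves the vertical part of the bracket of horizontal fields $v,w$, which is $-\varepsilon\sum_aF_a(v,w)Z_a$. Taking inner products of two such brackets gives $\varphi^*\Theta'=\Theta$ locally.

The map $\varphi$ extends to a global isometry. The identity then holds everywhere, since both sides are parallel. ∎

### The examples

Let $B_1,\dots,B_m$, with $m\ge2$, be spheres as in Lemma 4.1 with distinct values of $\delta$. Write $h_j$ for their metrics and $\omega_j$ for their area forms. Each $B_j$ is Kähler. It carries a circle bundle $S_j\cong S^3$ with a connection satisfying $d\eta_j=\frac12\omega_j$.

Let $X=B_1\times\dots\times B_m$, with the product metric $h$. By Lemma 4.1, every isometry of $X$ preserves every $\omega_j$. This remains true after multiplying $X$ by a round sphere of dimension at least two.

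For $\sigma\in\{\pm1\}^m$, let $P_\sigma\to X$ be the circle bundle with connection $\theta_\sigma$ and curvature
$$F_\sigma=\tfrac12\sum_j\sigma_j\omega_j.$$
It is unique up to isomorphism, since $X$ is simply connected. Give it the metric $h+\varepsilon^2\theta_\sigma^2$.

The Euler class has value $\pm1$ on each factor, so $P_\sigma$ is simply connected. Orientation-reversing diffeomorphisms of the factors show that all $P_\sigma$ are diffeomorphic.

Fix $j$. Let $Y$ be the circle bundle over $\prod_{i\ne j}B_i$ with connection $\theta_Y$, curvature $\frac12\sum_{i\ne j}\sigma_i\omega_i$ and metric $\sum_{i\ne j}h_i+\varepsilon^2\theta_Y^2$. Form $M^\pm$ from $S_j$ and $Y$. The form $\theta_Y\pm\eta_j$ descends to a connection on $M^\pm\to X$. This identifies $M^\pm$ isometrically with the manifold $P_\sigma$ having $\sigma_j=\pm1$.

By Theorem 3.1, changing one sign preserves the Hodge spectrum. So all $P_\sigma$ are Hodge isospectral.

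By Lemma 4.2, for small $\varepsilon$ the manifolds $P_\sigma$ and $P_{\sigma'}$ are nowhere locally isometric unless $F_\sigma\otimes F_\sigma=F_{\sigma'}\otimes F_{\sigma'}$, that is, unless $\sigma'=\pm\sigma$. This gives $2^{m-1}$ metrics in dimension $2m+1$.

**Dimensions $d=5$ and $d\ge7$.** For $m=2$, the manifold is diffeomorphic to the quotient of pairs of unit quaternions by $(a,b)\sim(ae^{i\tau},be^{i\tau})$. The map $(a,b)\mapsto(aS^1,ba^{-1})$ identifies it with $S^2\times S^3$.

For $d\ge7$, multiply both metrics by a round $S^{d-5}$. Separation of variables preserves Hodge isospectrality, and Lemma 4.2 applies over $B_1\times B_2\times S^{d-5}$.

**Dimension $d=6$.** Take $S=S_1$ and $Y=(\mathbb R/2\pi\mathbb Z)\times S_2$. With $\tau$ the coordinate on the first factor, put
$$V=\partial_\tau,\qquad g_Y=h_2+\varepsilon^2(d\tau^2+d\tau\,\eta_2+\eta_2^2).$$
The slice $\tau=0$ identifies $M^\pm$ with $S_1\times S_2\cong S^3\times S^3$, carrying the metric
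$$h_1+h_2+\varepsilon^2(\eta_1^2\pm\eta_1\eta_2+\eta_2^2).$$
These are torus bundle metrics as in Lemma 4.2, and
$$\Theta^+-\Theta^-=\tfrac14(\omega_1\otimes\omega_2+\omega_2\otimes\omega_1)\ne0.$$
Every isometry of the base fixes $\Theta^\pm$. Theorem 3.1 and Lemma 4.2 complete the proof. ∎

## 5. Proof of Theorem B

Choose $\lambda_0,\dots,\lambda_4\in\mathbb C$ such that the ten numbers $\lambda_j,\bar\lambda_j$ are algebraically independent over $\mathbb Q$. Let
$$B=\Bigl\{\sum z_j^2=\sum\lambda_jz_j^2=0\Bigr\}\subset\mathbb{CP}^4.$$
This is an anticanonically embedded del Pezzo surface of degree four. It is simply connected, contains lines, and has $b_2=6$. By Tian [Ti] it has a Kähler–Einstein metric $h$, which we normalize by $\operatorname{Ric}_h=10h$.

The surface $B$ has no antiholomorphic automorphism. Such a map would give an isomorphism from $B$ to the surface $\overline B$ defined by the $\bar\lambda_j$. The isomorphism would be projective linear, because both embeddings are anticanonical. It would identify the two pencils of quadrics and their five singular members. A cross-ratio of four of the $\lambda_j$ would then equal a cross-ratio of four of the $\bar\lambda_j$, contradicting algebraic independence.

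Since $[10\omega]=2\pi c_1(B)$, there is a circle bundle $S\to B$ with $d\eta=10\omega$. Apply Theorem 3.1 with $Y$ a second copy of $S$, carrying the metric $h+\eta^2/25$. As in Section 4, we obtain Hodge isospectral circle bundles $M^\pm\to B\times B$ with metrics
$$h\oplus h+\tfrac1{25}\theta_\pm^2,\qquad d\theta_\pm=10(\omega_2\pm\omega_1).$$
These are the standard Sasaki–Einstein metrics over the Kähler–Einstein manifolds $B\times B$ and $\overline B\times B$; see [BG]. Indeed, $d(\theta_\pm/5)$ is twice the Kähler form, and the formulas in Lemma 4.2 give $\operatorname{Ric}=8g$.

The Euler class has value $\pm1$ on a line, so $M^\pm$ is simply connected. The Gysin sequence gives $b_2(M^\pm)=11$.

Suppose that $M^+$ and $M^-$ have isometric nonempty open subsets. Einstein metrics are real-analytic [Be, 5.26], so there is a global isometry $\Phi:M^+\to M^-$. It induces an isometry of the metric cones, which are Kähler of real dimension 10.

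By Gallot's theorem [Ga], the cone over a closed simply connected manifold has irreducible holonomy unless the manifold is the unit round sphere. So both cones are irreducible. Their parallel endomorphisms form a real division algebra containing $\mathbb C$. It cannot be $\mathbb H$, since 4 does not divide 10. Hence the parallel complex structure is unique up to sign, and $\Phi^*\theta_-=\pm\theta_+$.

Therefore $\Phi$ descends to an isometry $\varphi$ of $B\times B$ with
$$\varphi^*(\omega_2-\omega_1)=\pm(\omega_2+\omega_1).$$
The manifold $B$ is de Rham irreducible, because a reducible closed simply connected 4-manifold is diffeomorphic to $S^2\times S^2$. Up to exchanging the factors, $\varphi$ is thus a product of two isometries of $B$. By the displayed equation, one of them sends $\omega$ to $-\omega$. That isometry is antiholomorphic, a contradiction. ∎

## 6. Proof of Theorem C

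### The Lie algebra and the metrics

Use a formal variable $t$ to record degrees, and define the 13-dimensional real vector space
$$\mathfrak g=\mathfrak g_1\oplus\mathfrak g_2\oplus\mathfrak g_3\oplus\mathfrak g_4=\mathbb C^2t\oplus\mathfrak u(2)t^2\oplus\mathbb C^2t^3\oplus i\mathbb R\,t^4.$$
For column vectors $v,w\in\mathbb C^2$ and $a\in\mathfrak u(2)$, put
$$[vt,wt]=(wv^*-vw^*)t^2,$$
$$[at^2,vt]=(av+(\operatorname{tr}a)v)t^3,$$
$$[vt,wt^3]=(v^*w-w^*v)t^4.$$
All other brackets between homogeneous elements are zero, except those forced by antisymmetry.

To verify the Jacobi identity, write $\mathfrak{su}(3)=\mathfrak k\oplus\mathfrak p$ using
$$a\mapsto\begin{pmatrix}a&0\\0&-\operatorname{tr}a\end{pmatrix}\in\mathfrak k,\qquad v\mapsto\begin{pmatrix}0&v\\-v^*&0\end{pmatrix}\in\mathfrak p.$$
Then $\mathfrak pt\oplus\mathfrak kt^2\oplus\mathfrak pt^3\oplus\mathfrak kt^4$ is a subalgebra of $\mathfrak{su}(3)\otimes\mathbb R[t]/(t^5)$. Its quotient by the central ideal $\mathfrak{su}(2)t^4$ is $\mathfrak g$.

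The algebra $\mathfrak g$ is four-step nilpotent and is generated by $\mathfrak g_1$. Its structure constants in the standard basis are rational. By Mal'cev's criterion, the corresponding simply connected group $G$ has lattices [CG, Chapter 5].

The group $U(2)$ acts by automorphisms:
$$A(vt+at^2+wt^3+zt^4)=(Av)t+(AaA^{-1})t^2+(Aw)t^3+zt^4.$$
With $|a|^2=\operatorname{tr}(a^*a)$, define
$$q_s=|v|^2+|a|^2+|w|^2+|z|^2+\operatorname{Re}\bigl(e^{is}\det(v,w)\bigr).$$
This form is positive definite, since $|\det(v,w)|\le|v||w|$. Its key property is
$$A^*q_0=q_s\quad\text{for every }A\in U(2)\text{ with }\det A=e^{is}.\tag{4}$$
Here and below, $A^*$ denotes pullback by the automorphism $A$.

### Isospectrality

**Lemma 6.1.** *For every coadjoint orbit $\mathcal O\subset\mathfrak g^*$ and every $s$, some $A\in U(2)$ with $\det A=e^{is}$ preserves $\mathcal O$.*

*Proof.* Identify $\mathfrak g^*$ with $\mathfrak g$ using the $U(2)$-invariant form $|v|^2+|a|^2+|w|^2+|z|^2$. Write $f=(f_1,f_2,f_3,f_4)$.

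It suffices to find $f\in\mathcal O$ and a complex line $\ell\subset\mathbb C^2$ such that
$$f_1,f_3\in\ell,\qquad f_2\ell\subset\ell.$$
The matrix $A$ equal to $1$ on $\ell$ and to $e^{is}$ on $\ell^\perp$ then fixes $f$. We move $f$ within $\mathcal O$ by the maps $f\mapsto f\circ\exp(\operatorname{ad}y)$.

*Case 1: $f_4\ne0$.* The pairing $\mathfrak g_1\times\mathfrak g_3\to\mathfrak g_4$ is nondegenerate. So a suitable $y\in\mathfrak g_1$ makes $f_3=0$. A suitable $y\in\mathfrak g_3$ then makes $f_1=0$ without changing the other components. Take $\ell$ to be an eigenline of $f_2$.

*Case 2: $f_4=0$ and $f_3\ne0$.* Choose a unitary basis with $f_3=re_1$, $r>0$, and let $\ell=\mathbb Ce_1$. The element $y=\zeta e_2t$, with $\zeta\in\mathbb C$, fixes $f_3$ and changes $f_2$ by the functional $a\mapsto-r\operatorname{Re}(\zeta a_{12})$. So we can make $f_2$ diagonal.

Next, $y=at^2$ with $a$ off-diagonal changes only $f_1$, adding $-rae_1$. This is an arbitrary vector of $\mathbb Ce_2$, so we can arrange $f_1\in\ell$.

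*Case 3: $f_3=f_4=0$.* The element $y=vt$ changes only $f_1$, adding $2f_2v$. Since $f_2$ is skew-Hermitian, we can arrange $f_1\in\ker f_2$. Take $\ell$ to be an eigenline of $f_2$ containing $f_1$. ∎

Under right translation, $L^2(\Gamma\backslash G)$ is a Hilbert sum of irreducible representations $(\pi,H)$. By (4), all $q_s$ have the same volume form. The forms on $\Gamma\backslash G$ decompose accordingly into summands $H\otimes\Lambda\mathfrak g^*_{\mathbb C}$, which are orthogonal for every $q_s$.

On the smooth vectors of a summand,
$$d=\sum_j\pi(X_j)\otimes(X^j\wedge{})+1\otimes d_{\mathfrak g}.$$
Here $X_j$ and $X^j$ are dual bases, and $d_{\mathfrak g}$ is the differential on left-invariant forms. The formal adjoint of $d$ for any $q_s$ also preserves the smooth vectors of the summand.

Fix $\pi$ and $s$. Kirillov's bijection between irreducible representations and coadjoint orbits is equivariant under automorphisms [CG, Chapter 2]. Lemma 6.1 therefore gives $A$ with $\det A=e^{is}$ and a unitary operator $\mathcal U$ on $H$ such that
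$$\mathcal U\pi(Ax)=\pi(x)\mathcal U\qquad(x\in G).$$
The operator $\mathcal U\otimes A^*$ preserves degree and smooth vectors, and it commutes with $d$. By (4), it is unitary from the $q_0$ inner product to the $q_s$ inner product. Hence it intertwines the two Laplacians on this summand. Summing over the summands proves part 1.

### The family is not a Gordon–Wilson deformation

**Lemma 6.2.** *Suppose that $\varphi\in\operatorname{Aut}(\mathfrak g)$ induces the identity on $\mathfrak g/[\mathfrak g,\mathfrak g]$, and that $\varphi^*q_{s'}=q_s$. Then $s=s'$ in $\mathbb R/2\pi\mathbb Z$.*

*Proof.* Define $J(v_1,v_2)=(-\bar v_2,\bar v_1)$, so that $(Jv)^*w=\det(v,w)$. With $R_s=\frac12e^{-is}J$,
$$q_s=\tfrac34|v|^2+|a|^2+|w+R_sv|^2+|z|^2.\tag{5}$$
So the $q_s$-orthogonal splitting of the lower central series is
$$\{vt-(R_sv)t^3:v\in\mathbb C^2\}\oplus\mathfrak g_2\oplus\mathfrak g_3\oplus\mathfrak g_4.$$

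The map $\varphi$ acts trivially on each successive quotient of that series. It also carries the splitting for $s$ to the splitting for $s'$. Thus it is the identity on $\mathfrak g_2\oplus\mathfrak g_3\oplus\mathfrak g_4$, and
$$\varphi(vt)=vt+(\kappa Jv)t^3,\qquad\kappa=\tfrac12(e^{-is}-e^{-is'}).$$
Since $\varphi$ is an automorphism,
$$0=[\varphi(vt),\varphi(wt)]-\varphi[vt,wt]=4i\operatorname{Im}\bigl(\bar\kappa\det(v,w)\bigr)t^4$$
for all $v,w$. Hence $\kappa=0$. ∎

Fix $s_0$. Suppose that $(\Gamma\backslash G,q_s)$ is isometric to $(\Gamma\backslash G,\Psi^*q_{s_0})$, with $\Psi$ a $\Gamma$-almost inner automorphism.

By Wilson [Wi], every isometry between left-invariant metrics on $G$ is an automorphism followed by a left translation. Lifting our isometry therefore gives an automorphism $\psi$ such that $\psi(\Gamma)$ is conjugate to $\Gamma$ and $(\Psi\psi)^*q_{s_0}=q_s$.

The image of $\Gamma$ in $\mathfrak g/[\mathfrak g,\mathfrak g]$ is a lattice. The automorphism $\Psi$ fixes this lattice pointwise, so it acts trivially on the quotient. The map induced by $\Psi\psi$ thus preserves the lattice. By (5), it also preserves the quotient form $\frac34|v|^2$. So it belongs to a fixed finite group.

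If two parameters $s,s'$ give the same element of this finite group, then Lemma 6.2, applied to $(\Psi'\psi')^{-1}\Psi\psi$, gives $s=s'$. This proves part 2. ∎

## 7. A simple algebra of almost inner derivations

A derivation $D$ of a Lie algebra $\mathfrak s$ is *almost inner* if $Dx\in[\mathfrak s,x]$ for every $x$. These derivations form a Lie algebra $\mathrm{AID}(\mathfrak s)$ containing $\mathrm{Inn}(\mathfrak s)$ as an ideal [BDV].

Kunyavskii and Ostapenko asked whether the quotient can be non-abelian, or non-solvable, in characteristic zero [KO, Questions 4.1(i) and 4.2(i)]. They expected it to be solvable. Dietrich and de Graaf [DdG] found a non-abelian example in positive characteristic.

**Proposition 7.1.** *Let $\mathfrak s=\operatorname{Im}\mathbb H\ltimes\mathbb H$ be the 7-dimensional real Lie algebra with*
$$[(a,v),(b,w)]=(ab-ba,\ aw-bv).$$
*Then $\mathrm{AID}(\mathfrak s)/\mathrm{Inn}(\mathfrak s)\cong\mathfrak{su}(2)$.*

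*Proof.* By Whitehead's lemma, we may alter any derivation by an inner one so that it vanishes on $\operatorname{Im}\mathbb H$. It preserves the radical $\mathbb H$ and commutes there with left multiplication. So it equals $D_u(a,v)=(0,vu)$ for some $u\in\mathbb H$.

Every $D_u$ is a derivation. It is inner only for $u=0$, because $\operatorname{Im}\mathbb H$ has zero centralizer in $\mathfrak s$.

Let $u$ be imaginary. If $a\ne0$, then
$$D_u(a,v)=[(0,-a^{-1}vu),(a,v)].$$
If $a=0$ and $v\ne0$, then
$$D_u(0,v)=[(vuv^{-1},0),(0,v)].$$
So $D_u$ is almost inner.

Conversely, $D_u(0,1)\in[\mathfrak s,(0,1)]$ forces $u$ to be imaginary. Thus $u\mapsto-D_u$ induces an isomorphism from $\operatorname{Im}\mathbb H\cong\mathfrak{su}(2)$ onto the quotient. ∎
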